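# Hamilton cycles in expanders of large constant girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all $d\ge3$ and $\gamma>0$, every $d$-regular graph of sufficiently large constant girth whose nontrivial eigenvalues have absolute value at most $(1-\gamma)d$ is Hamiltonian. In particular, Thomassen's conjecture on cubic graphs of large cyclic connectivity holds for such expanders. Moreover, every 2-factor is close to a Hamilton cycle. We deduce that every $r$-colouring of the edges admits a Hamilton cycle with linear colour bias essentially if and only if the independence ratio is below $(r-1)/(2r)$.

## 1 Introduction

Sparse random graphs contain Hamilton cycles almost as soon as their degrees permit. This goes back to Pósa [Po] for binomial random graphs, and to Robinson and Wormald [RW] for random $d$-regular graphs with $d\ge3$. One way to measure how varied these cycles are is to let an adversary colour the edges. Let $M(G,r)$ be the largest $M$ such that every $r$-colouring of $E(G)$ admits a Hamilton cycle with $M$ edges of one colour. Gishboliner, Krivelevich and Michaeli [GKM] proved that above the Hamiltonicity threshold, typically $M(G(n,p),r)=(2/(r+1)-o(1))n$, well beyond the trivial bound $n/r$. For dense graphs and subgraphs of random graphs, see [BCJP, FHLT, BCL].

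Which deterministic property is responsible for such a rich supply of Hamilton cycles? The natural candidate is expansion. Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [DMMPS] proved the conjecture of Krivelevich and Sudakov [KS] that a $d$-regular graph is Hamiltonian if its nontrivial eigenvalues have absolute value at most $d/C$, for a large constant $C$. Bradač and Janzer [BJ] and Müyesser [Mu] allow a much smaller spectral gap when the degree is at least polylogarithmic.

None of these results applies to small degrees. Cubic graphs present a particular difficulty: the end of a Hamilton path admits only one rotation besides undoing the previous one, so Pósa's rotations do not branch. Here the guiding problem is a conjecture attributed to Thomassen, that every cubic graph of sufficiently large cyclic edge-connectivity is Hamiltonian.

We show that expansion suffices in every degree, once cycles of bounded length are excluded. A **$(d,\gamma)$-expander** is a $d$-regular graph all of whose adjacency eigenvalues, apart from one copy of $d$, have absolute value at most $(1-\gamma)d$. The number of vertices is always $n$.

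**Theorem 1.1.** *For all $d\ge3$ and $\gamma,\varepsilon>0$ there is $g_0$ such that every $(d,\gamma)$-expander $G$ of girth at least $g_0$ is Hamiltonian. Moreover, every 2-factor of $G$ differs from some Hamilton cycle in at most $\varepsilon n$ edges.*

The girth bound does not depend on $n$. Some such bound is needed, since inserting a bounded non-Hamiltonian gadget into an expander leaves a positive spectral gap. In a cubic graph other than $K_4$ and $K_{3,3}$, the girth is at least the cyclic edge-connectivity, so we obtain the following.

**Corollary 1.2.** *For every $\gamma>0$ there is $k$ such that every cyclically $k$-edge-connected $(3,\gamma)$-expander is Hamiltonian.*

Theorem 1.1 also applies, for each $d\ge3$, to all connected non-bipartite $d$-regular Ramanujan graphs of large enough girth. These include all sufficiently large cubic Cayley graphs of Morgenstern [Mo]. We do not treat bipartite expanders.

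The second assertion of Theorem 1.1 lets us determine when colour bias is unavoidable. Write $\alpha(G)$ for the independence number.

**Theorem 1.3.** *For all $d\ge3$, $r\ge2$ and $\gamma>0$ there is $c>0$ with the following property. Let $\varepsilon>0$, let $G$ be a $(d,\gamma)$-expander of girth at least $g_0(d,r,\gamma,\varepsilon)$, and put $D=\max\{0,\frac{r-1}{2r}n-\alpha(G)\}$. Then*
$$\frac nr+cD-\varepsilon n\le M(G,r)\le \frac nr+2D+2 .$$

For example, two colours force no bias in cubic graphs. In contrast, Hoffman's bound shows that non-bipartite Ramanujan graphs of degree $d\ge35$ and large girth have linear bias for every fixed $r$.

The proof of Theorem 1.1 has two stages. First we flip the given 2-factor along sparse random alternating paths, and keep a still sparser network of alternating paths with which to repair it. The local lemma makes the resulting spanning subgraph have *logarithmic* girth, while the network remains an expander.

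In the second stage we build, inside this subgraph, an absorber that can merge all cycles passing through it. We then find disjoint alternating cycles which meet every long path of the 2-factor, and flip them at random. A cycle of the new 2-factor behaves like a random walk, and the local lemma forces all of these walks to hit the absorber.

Several ingredients have precedents. Kun [Ku] used the local lemma to find subgraphs of large girth in powers of expanders, and our treatment of connected sets follows Bilu and Linial [BL]. Routing by random walks comes from Broder, Frieze and Upfal [BFU], and routing by Haxell's theorem is standard. Our switches are versions of the comparators in [HMMP, DMMPS], and we merge cycles as in Kotzig's argument for Euler tours.

**Organisation.** Section 2 contains the first stage. Section 3 constructs the absorber, and Section 4 the alternating cycles. Theorems 1.1 and 1.3 are proved in Sections 5 and 6.

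**Notation and terminology.** A **dart** is an edge with a direction. Given a 2-factor $F$, a walk is **alternating** if its edges lie alternately in and outside $F$. Such a walk never backtracks. The phrase "by girth" refers to the fact that two distinct non-backtracking walks with the same ends have total length at least the girth. We omit inessential rounding.

## 2 A flexible subgraph of logarithmic girth

In this section we construct the following object.

**Definition 2.1.** A **$T$-guide** for a 2-factor $F$ is a digraph whose vertices, called **states**, are darts of $F$. An **arc** from $x$ to $y$ is an alternating path of length at most $T$, with first dart $x$, last dart $y$, and no other state. We require:

- **(G1)** All in- and out-degrees equal some $K$ with $2\le K\le T$. At least $K|S|/10$ arcs leave each set $S$ of at most half the states.
- **(G2)** Every path of $T$ edges in $F$ has an edge lying on an arc.
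- **(G3)** Every state starts two arcs which agree up to and including an edge outside $F$, and then take different edges.
- **(G4)** The union $H$ of $F$ and all arcs has girth greater than $(\log n)/T$.

**Theorem 2.2.** *For all $d\ge3$ and $\gamma,\varepsilon>0$ there are $T,g_0$ such that the following holds. If $F_0$ is a 2-factor of a $(d,\gamma)$-expander $G$ of girth at least $g_0$, then some 2-factor $F$ with $|F\triangle F_0|\le\varepsilon n$ has a $T$-guide.*

We need a form of the local lemma. Select the elements $W$ of a finite set independently, with probabilities $q(W)$. A **pattern** $E=(E^+,E^-)$ is the event that all of $E^+$ and none of $E^-$ is selected, where $E^+\cup E^-\neq\varnothing$. Given numbers $a(W),b(W)\in(0,1]$, its **mass** is
$$x(E)=\mathbb P(E)\exp\Big(\sum_{W\in E^+}a(W)+\sum_{W\in E^-}b(W)\Big).$$

**Lemma 2.3.** *Suppose that for every $W$, the bad patterns with $W\in E^-$ have total mass at most $a(W)/2$, and those with $W\in E^+$ have total mass at most $b(W)/2$. Then with positive probability no bad pattern occurs.*

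*Proof.* Joining contradictory patterns gives a lopsidependency graph [MT, Section 6]. As $1-x\ge e^{-2x}$ for $0\le x\le1/2$, we have $\mathbb P(E)\le x(E)\prod_{E'\sim E}(1-x(E'))$. The lopsided local lemma applies. ∎

### The random choice

We take $k$ large, then $j_0$ large, and finally $g_0$ large. Note that $n\ge g_0$. In this section implied constants depend only on $d,\gamma$, and $o(1)$ refers to $k\to\infty$. Put
$$\eta=k^{-5},\quad p=k\eta,\quad \theta=k^{-2},\quad t=\lceil\log^2k\rceil,\quad \Delta=t^2,\quad \beta=2(d-2),\quad \xi=\frac1{100\beta^2}.$$

Let $A_1$ and $A_0$ be the transition matrices of the simple random walks on $F_0$ and $G-F_0$. Let $P=A_0A_1$ and $\tilde P=(I+P)/2$. For a unit vector $f\perp\mathbf 1$, put $f_i=A_if$ and $\lambda=2/d$. Then
$$\langle f,Pf\rangle=\langle f_0,f_1\rangle\le\big\langle(1-\lambda)f_0+\lambda f_1,\ \lambda f_0+(1-\lambda)f_1\big\rangle\le1-\gamma,$$
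because the last two vectors have norms at most $1-\gamma$ and $1$. Thus $\|\tilde Pf\|^2\le1-\gamma/2$. The doubly stochastic matrix $Q=P^t\tilde P^tA_0$ therefore has norm $\sigma=o(\eta)$ on $\mathbf 1^\perp$.

Give an $F_0$-alternating walk with $i$ edges in $F_0$ and $j$ other edges the weight $w=2^{-i}(d-2)^{-j}$. For a given length and type of first edge, the walks with a given vertex in a given position have total weight 1. We independently select directed alternating paths of two kinds.

- A **cutter** $W$ has $2k-1$ edges, the first and last in $F_0$. Put $q(W)=\eta w(W)$ and $b(W)=\theta q(W)$.
- A **connector** $c$ has $2(t+j)+1$ edges with $0\le j\le t$, the first and last outside $F_0$. Put $q(c)=\frac\Delta\eta2^{-t}\binom tjw(c)$ and $b(c)=\eta\theta q(c)$.

For both kinds put $a=\eta^2$. Note that $d^{-O(t)}\le q(c)\le1$.

The cutters starting, or ending, at a given vertex have total probability $\eta$. Those containing a given edge of $F_0$ have total $p$. Those containing a given alternating path $e'fe''$ with $f\notin F_0$ have total $(p-\eta)/\beta$. The connectors from $u$ to $v$ have total $\Delta Q(u,v)/\eta$.

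The last vertex of a selected cutter is a **source**, and its first vertex is a **sink**. A **link** is a triple $(W,c,W')$ in which the connector $c$ runs from the last vertex of the cutter $W$ to the first vertex of the cutter $W'$. It is **present** if all three members are selected. The vertices and edges of a link are those of $c$. The links through a given vertex have total probability $O(\eta\Delta t)$.

We forbid the following events.

- **(B1)** Two selected cutters meet; or a present link meets a third selected cutter; or two present links with no common cutter meet; or two present links with a common cutter share more than $t/2$ edges.
- **(B2)** For some alternating path $I$ of four edges, starting outside $F_0$, the number of selected connectors that start with $I$ and end at a sink is not $(1\pm\xi)\Delta/\beta^2$. The same is forbidden with directions reversed and sources in place of sinks.
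- **(B3)** For some vertex sets $S,S'$ with $s=|S|+|S'|\le1.1\eta n$, more than $3\Delta s/8$ selected connectors run from $S$ to $S'$.
- **(B4)** More than $1.1\eta n$ cutters are selected.

**Claim 2.4.** *These events are covered by patterns which contribute $o(a(W))$ and $o(b(W))$ to the two sums in Lemma 2.3.*

*Proof.* In (B1) each pattern asks for at most six selected elements, so $x(E)\le2\mathbb P(E)$. Given that a particular cutter is selected, the expected number of these patterns containing it is
$$O(\eta k^2+\eta k\Delta t+\eta\Delta^2t^2+\Delta^22^{-t/4})=o(\theta).$$
For a particular connector we gain a further factor $\eta^2$ from its two cutters.

For (B2), reveal all connectors starting with $I$, and then all cutters starting at the ends of the selected ones. Each bad outcome is a pattern. The quantity in (B2) is a sum of independent indicators with mean $(1-O(\eta))\Delta/\beta^2$, so the bad outcomes have probability $e^{-\Omega(\Delta)}$.

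If $N_1$ connectors and $N_2$ cutters are found to be selected, the exponent $Z$ in the definition of mass is at most $\theta\Delta+2\theta\eta N_1+\eta^2N_2$. Hence $\mathbb Ee^{2Z}=e^{O(\theta\Delta)}$. By Cauchy–Schwarz the total mass is $e^{-\Omega(\Delta)}$. The same calculation works after conditioning on one cutter $W$ being selected, so the patterns with $W\in E^+$ have mass $q(W)e^{-\Omega(\Delta)}$. Each element is relevant to only $d^{O(t)}$ paths $I$, and $t=o(\Delta)$.

In (B3) it suffices to consider pairs $(S,S')$ that are connected in the bipartite graph defined by all connectors. There are $d^{O(ts)}$ of these through a given vertex. Reveal all connectors from $S$ to $S'$. The expected number selected is at most
$$\frac\Delta\eta\Big(\frac{|S||S'|}n+\sigma\sqrt{|S||S'|}\Big)\le0.28\Delta s .$$
As before, the bad outcomes have mass $e^{-\Omega(\Delta s)}$, and we sum over $s$. Similarly, (B4) has mass $e^{-\Omega(\eta n)}$, which is negligible when $g_0$ is large. ∎

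### Excluding short cycles

Let $F_1$ be the symmetric difference of $F_0$ with the selected cutters. Let $H_1$ be the union of $F_1$ and the present links.

We encode paths in $H_1$ as sequences of steps between **nodes**. A node is a dart of $F_0$ or a **hub**, which is a vertex labelled "source" or "sink". Each link has a hub at either end. There are three kinds of step, each with its own demands.

1. A **straight step** goes from a dart $uv$ to the next dart $vw$ along $F_0$. It demands that no cutter containing $vw$ is selected.
2. A **jump** goes from a dart $uv$ to a dart $v'w$, where $vv'\in G-F_0$. It specifies a cutter containing $vv'$ but neither $uv$ nor $v'w$, and demands that it is selected.
3. A **link step** specifies a link and demands that it is present. It starts at a hub of the link or at a dart with head on the link. It ends at a different hub of the link or at a dart with tail on the link. If it starts at a hub, the cutter at that hub is neither specified nor demanded.

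An **itinerary** is a sequence of consecutive steps whose demands concern disjoint sets of elements. It defines a pattern, whose mass is the product of the masses of its steps. For a small $c_0=c_0(k)>0$ we also forbid:

- **(B5)** itineraries of $j_0$ steps, all straight steps or jumps;
- **(B6)** itineraries of between $j_0$ and $c_0\log n$ steps whose ends are within distance $40k$ in $G$.

**Claim 2.5.** *For fixed $k$, the total mass of these patterns involving a given element tends to 0 as $j_0\to\infty$, uniformly in large $n$.*

*Proof.* Only boundedly many steps involve a given element. It therefore suffices to consider itineraries through a given node $y$.

Let $\mathbf M$ be the matrix of total masses of steps. Straight steps and jumps contribute at most
$$\mathbf M_0=e^{-p+\theta p}\,\mathbf S+e^{\eta^2}(p-\eta)\,\mathbf J .$$
Here $\mathbf S$ shifts darts along $F_0$, and $\mathbf J$ is the doubly stochastic matrix of a uniformly random jump. The row and column sums of $\mathbf M_0$ are $1-\eta+O(k^{-6})\le1-\eta/2$. Thus (B5) contributes at most $(j_0+1)(1-\eta/2)^{j_0}$.

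For (B6), restrict all matrices to the nodes within $c_0\log n$ steps of $y$. These lie on at most $\sqrt n$ vertices if $c_0$ is small. Let $f$ be a function supported on the darts among them, and let $\varphi(v)$ be the sum of $|f|$ over the four darts at $v$. For every edge $uv$ of $G$, the darts at $u$ can be matched to those at $v$ by straight steps or jumps, taken in either direction. Hence
$$\langle f,(I-\mathbf S)f\rangle+\langle f,(I-\mathbf J)f\rangle=\Omega\Big(\sum_{uv\in G}(\varphi(u)-\varphi(v))^2\Big)=\Omega(\|f\|^2),$$
where the last estimate uses the spectral gap and the small support of $\varphi$. It follows that $\langle f,\mathbf M_0f\rangle\le(1-\Omega(p))\|f\|^2$.

Link steps from darts to darts, darts to hubs, and hubs to darts have row and column sums $O(\eta\Delta t^2)$, $O(\eta\Delta t)$ and $O(\Delta t)$, respectively. Those between hubs are bounded by $2\Delta Q$ or its transpose, so their restricted norm is at most $2\Delta(\sigma+n^{-1/2})=o(1)$. Conjugate $\mathbf M$ by a diagonal matrix so that both mixed blocks have norm $O(\sqrt\eta\,\Delta t)$. Since $\eta\Delta^2t^2=o(p)$, the conjugated matrix satisfies
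$$\langle f,\mathbf Mf\rangle\le(1-\Omega(p))\|f\|^2 .$$

Consequently, for some $z=1+\Omega(p)$, the series $\mathbf G=\sum_j(z\mathbf M)^j$ converges and has norm bounded in terms of $k$. Let $\mathbf B$ be the 0–1 matrix recording which nodes are within distance $40k$. Its norm is also bounded in terms of $k$. Splitting each itinerary at $y$, we see that (B6) contributes at most $z^{-j_0}(\mathbf{GBG})(y,y)$. ∎

By Lemma 2.3, fix a selection avoiding (B1)–(B6). From now on cutters are selected and links are present. By (B1) and girth, the cutters are disjoint, and a link meets them only at its ends. Two links meet only in a path of at most $t/2$ edges starting at a common hub.

**Claim 2.6.** *The graph $H_1$ has girth at least $\frac12c_0\log n$, and $F_1$ has no path of $2j_0+2$ edges.*

*Proof.* Call a path $R$ in $H_1$ **taut** if any two of its vertices at distance at most $20k$ in $G$ are at distance at most $20k$ along $R$. We show that a taut path yields an itinerary whose demands hold.

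Take the maximal nontrivial subpaths of $R$ in the union of the links. Cover each by a shortest sequence of links in which consecutive links share a hub. Within $R$, these subpaths and the edges of $F_1-F_0$ are preceded and followed by edges of $F_0$. After deleting $O(t)$ edges at each end, $R$ therefore splits into straight steps, jumps and link steps, each accounting for $O(t)$ edges. All their demands hold. We check that they concern disjoint sets.

If two of the covering links share a hub, then by tautness and girth their union contains the part of $R$ between them. So they are consecutive in one covering sequence, and the cutter at that hub is demanded only once there.

Any other repetition of a selected cutter gives two of its vertices, separated by one of its $F_0$-edges, which lie on $R$ or on covering links. By tautness they are joined by a walk of length $O(k)$ in $H_1$. By girth this walk uses that $F_0$-edge, which is not in $H_1$.

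Finally, suppose a cutter, selected or not, contains the new edges of two straight steps. Then it contains the part of $R$ between them, and hence two consecutive edges of $F_0$. This is impossible.

Now suppose $H_1$ has a cycle shorter than $\frac12c_0\log n$. A shortest path that is not taut is also shorter than this. Its ends are within distance $20k$, so it has at least $g_0-20k$ edges. Deleting its last edge gives a taut path and an itinerary as in (B6), a contradiction.

A path of $2j_0+2$ edges in $F_1$ is taut by girth. Splitting it without link steps gives an itinerary as in (B5). ∎

### Proof of Theorem 2.2

The links form a bipartite graph between $N$ sources and $N$ sinks, where $N\le1.1\eta n$. All its degrees are $(1\pm\xi)\Delta$. We claim that it has a spanning regular subgraph of degree $K+1=\lfloor(1-10\xi)\Delta\rfloor$.

By the max-flow min-cut theorem, it suffices to check that $e(S,\overline{S'})\ge(K+1)(|S|-|S'|)$ for all sets $S$ of sources and $S'$ of sinks with $|S|>|S'|$. Taking complements and exchanging sides if necessary, assume $|S|+|S'|\le N$. It is enough that
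$$e(S,S')\le\Delta\big(9\xi|S|+(1-10\xi)|S'|\big).$$
This follows from the degree bound if $|S'|\le0.8|S|$, and from the absence of (B3) otherwise.

Keep only the links of this subgraph. Each hub loses at most $11\xi\Delta+1$ links. By the absence of (B2), every possible four-edge beginning at a hub is still used. Choose a perfect matching of links, and let $F$ be its symmetric difference with $F_1$. These links are disjoint, so $F$ is a 2-factor. Also $|F\triangle F_0|=O(\eta kn)\le\varepsilon n$.

On each matching link choose an edge outside $F_0$ that is more than $t/2$ edges from both ends. Direct it towards the source, and call it a state. Each nonmatching link $c$ gives an arc as follows. Start at the state of the matching link at the source of $c$, and follow that link backwards until it meets $c$. Follow $c$ until it meets the matching link at its sink, and follow that link backwards to its state. This path is $F$-alternating, because the matching links have been flipped.

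The resulting digraph is $K$-regular. A set $S$ of at most $N/2$ states spans at most $3\Delta|S|/4$ arcs, which gives (G1). For (G3), take two links at the source that leave the matching link within two edges and separate from each other at their fourth edge. Claim 2.6 gives (G4).

For (G2), a path of $2j_0+4$ edges in $F$ has an interior edge $f\notin F_1$, which lies on a matching link $m$. At either end of $m$, some link separates from $m$ at its second edge. The two corresponding arcs cover all of $m$ except its end edges. If $f$ is an end edge, one of these arcs contains the other $F$-edge at the inner end of $f$. So (G2) holds for a suitable $T=T(k,j_0)$. ∎

## 3 Routing and the absorber

The next three sections prove the following.

**Theorem 3.1.** *Fix $d$ and $T$. If a 2-factor $F$ of a graph of maximum degree at most $d$ has a $T$-guide and $n$ is large, then some Hamilton cycle differs from $F$ in $o(n)$ edges.*

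We work inside the graph $H$ of (G4). Asymptotics now refer to $n\to\infty$, and constants may depend on $d,T$. Put $L=\log n$ and $\omega=\log L$. Let $g=cL$, where $c\le1/T$ is small enough that $d^g\le n^{1/4}$.

We use a standard consequence of the asymmetric local lemma, obtained by taking $x(E)=2\mathbb P(E)$.

**Lemma 3.2.** *Suppose each bad event depends on at most $k$ independent variables, and the probabilities of the bad events depending on any one variable sum to at most $1/(4k)$. Then all bad events can be avoided.*

A subgraph $Y$ is **$R$-convex**, where $R\le g/2$, if it contains every path of length at most $R$ between its vertices. Let $Y^s$ be the subgraph induced by the vertices within distance $s$ of $Y$. If $Y$ is $R$-convex and $2s<R$, then $Y^s$ consists of $Y$ with a tree attached through each edge leaving $Y$. Both $Y^s$ and any graph obtained from $Y$ by attaching rooted parts of these trees are $(R-2s)$-convex.

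### Two random walks

A **navigator** is a Markov chain on $\Theta(n)$ darts of $F$, with stationary probabilities $\Theta(1/n)$ and conductance $\Omega(1)$. Each transition has probability $\Omega(1)$, and is a path of length at most $T$ whose first and last darts are the old and new states. Trajectories are thus non-backtracking walks. The time reversal of a navigator is again a navigator, after reversing the darts.

By (G1) and (G2), the simple random walk on the guide is a navigator. We need a second one. A **crossing** is an occurrence in an arc of three consecutive edges $e',f,e''$ with $f\notin F$, read in either direction. To **take** the crossing is to enter $f$ along the $F$-edge other than $e'$, and leave along the $F$-edge other than $e''$.

**Lemma 3.3.** *There is a navigator on all darts of $F$ in which each transition either continues along $F$ or takes a crossing.*

*Proof.* As the guide is regular, an edge $e\in F$ is the first edge of equally many crossings, say $c(e)$, at each of its ends. Let $C=4\max c(e)$. Send flow $1/C$ along the transition taking each crossing. At a vertex with $F$-edges $e,e'$, send flow $1-(c(e)+c(e'))/C$ straight through in each direction. A dart on $e$ then has inflow and outflow $1-c(e)/C$. This defines a chain with the required stationary distribution.

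Write $x\approx y$ if $x,y$ are at bounded distance in its undirected transition graph, which has bounded degree. Straight transitions and crossings show that all $F$-darts pointing forwards along an arc are related by $\approx$, and so are their reversals. In (G3), the two diverging darts point in opposite directions along $F$. Hence each state of the guide is related to its reversal. By (G2), every dart is related to a state of the guide.

Thus every vertex of the transition graph is near the guide, and every arc is simulated by a bounded path. The transition graph therefore inherits expansion from (G1). ∎

Let $P$ be the matrix of a navigator and $\tilde P=(I+P)/2$. The powers of $P$ have column sums $O(1)$. By Cheeger's inequality [Mi], $\tilde P$ contracts mean-zero functions in the stationary $\ell^2$ norm by a constant factor. Choose $\ell=\Theta(L)$ so that $\ell/3$ lazy steps contract by $n^{-2}$. Entrywise, $P^t\le(2t+1)\tilde P^{2t}$. So for some $\kappa>0$,
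$$P^t(x,y)=O(e^{-\kappa s})\ \text{ if } s\le\min(t,g),\qquad P^t(x,y)=O(\ell/n)\ \text{ if }\ell/3\le t\le10\ell. \tag{1}$$

We also have an **entry bound**. If $Y$ is $R$-convex and $(s+1)T\le R/2$, then any given step after the first $s$ enters $Y$ with probability $O(e^{-\kappa s})$. Indeed, condition on the state $s$ steps before that step. Convexity leaves only one edge through which $Y$ can be entered, and (1) applies.

A **route** is a trajectory of between $\ell$ and $10\ell$ steps. Its **weight** is the product of its transition probabilities. Considering $P^\ell\tilde P^\ell$ shows that the routes from $x$ to $y$ have total weight $\Omega(1/n)$. By (1), this weight is $O(\ell^2/n)$. A vertex of a route is **$s$-deep** if it is at least $s$ steps from both ends.

**Lemma 3.4.** *Fix states $x,y$, a vertex $z$, and $s\le g$. The routes from $x$ to $y$ with either of the following properties have total weight at most $L^{O(1)}d^\rho e^{-\kappa s}/n$:*

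- *(a) an $s$-deep vertex is within distance $\rho$ of $z$;*
- *(b) two vertices at least $s$ steps apart, one of them $s$-deep, are within distance $\rho$.*

*Proof.* For (a), split the route near the vertex in question. Apply the second bound in (1) to the longer part, and the first bound to the other part.

For (b), split it into three parts. The middle part and at least one outer part have at least $s$ steps. So we may apply the two bounds in (1), in some order, to the middle part and one outer part. Sum over the remaining outer part, and over the $O(d^\rho)$ choices of a nearby state. ∎

**Lemma 3.5.** *Let $Y$ be $R$-convex, where $\omega^2\le R\le\omega^6$. Let $(x_i,y_i)$ be pairs of states of a navigator, lying in $Y$, such that the heads of the $x_i$ and the tails of the $y_i$ are distinct leaves of $Y$. Then there are routes $W_i$ from $x_i$ to $y_i$ which join these leaves by disjoint paths internally avoiding $Y$, and such that $Y\cup\bigcup W_i$ is $(R/\omega)$-convex.*

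*Proof.* Choose the $W_i$ independently, with probability proportional to weight. By (1), the law of an initial part of $W_i$ within its first half is at most $L^{O(1)}$ times that of the unconditioned chain. The same holds from the other end.

Put $\rho=R/\omega$, $s=\lfloor R/(20T)\rfloor-1$ and $Y'=Y^{R/10}$. Let $A_i$ be the event that $W_i$ meets $Y'$ other than in an initial and a final segment, or has property (b). The entry bound and Lemma 3.4 give $\mathbb P(A_i)=o(1)$.

Let $A_{ij}$ be the event that $W_i$ and $W_j$ have $s$-deep vertices within distance $\rho$. After $s$ steps, the chains started at different $x_j$ lie in different attached trees. Hence $\sum_jP^t(x_j,z)=O(e^{-\kappa s})$ for every state $z$ and all $t\ge s$, and similarly from the $y_j$. Conditioning on $W_i$ gives
$$\sum_{j\ne i}\mathbb P(A_{ij})\le L^{O(1)}d^\rho e^{-\kappa s}=o(1).$$
By Lemma 3.2 we can avoid all these events.

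Consider a path of length at most $\rho$, possibly trivial, between two points of the union. If both are $s$-deep, they lie fewer than $s$ steps apart on one route, and by girth the path follows that route. Otherwise the path lies in $Y'$. There the union consists of $Y$ and rooted paths in distinct attached trees, so it again contains the path. This proves disjointness and convexity. ∎

### The absorber

From now on put $R=\omega^3/2$.

**Lemma 3.6.** *There are a 2-factor $F'$, subgraphs $X\subseteq X^+$, and $m=ne^{-O(\omega^6)}$ with the following properties.*

- ***(A1)** $X^+$ is $R$-convex and has $o(n)$ vertices, and $F'$ agrees with $F$ outside $X^+$. For $1\le s\le R/2$, a ball of radius $s$ contains $O(s^3)$ vertices of $X^+$.*
- ***(A2)** A path of $F'$ avoiding $X$ never uses two consecutive edges of $X^+$. At least $m$ edges of $F'$ leave $X^+$ from vertices of $X$.*
- ***(A3)** If a 2-factor agrees with $F'$ at all vertices of $X$, and each of its cycles meets $X$, then changing only edges of $X$ turns it into a Hamilton cycle.*

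*Proof.* Greedily choose $m=\Theta(nd^{-\omega^6})$ states of the guide at mutual distance greater than $\omega^6$. Apply Lemma 3.5 to the guide to join each to itself. This gives disjoint alternating cycles $Z_1,\dots,Z_m$. Every vertex on them has one further $F$-edge, its **stem**.

Label each $Z_j$ as $u_0u_1\dots u_{2k-1}$, with indices modulo $2k$ and $u_{2i}u_{2i+1}\in F$, where $k$ depends on $j$. Apply Lemma 3.5 to the navigator of Lemma 3.3, after attaching the stems to be used, to make the following connections:

- join the stems of $u_i$ and $u_{-i}$ by a **rung**, for $2\le i\le k-1$;
- join the stem of $u_k$ in $Z_j$ to the stem of $u_1$ in $Z_{j+1}$ by a **tie**, for $j<m$.

Let $X$ be the union of the cycles, rungs and ties.

Each edge $f\notin F$ on a rung or tie comes from a crossing. The arc containing this crossing consists of $f$ and two paths in attached trees. Different edges $f$ use different trees. Attach these arcs to $X$, and use Lemma 3.5 in the guide to close them into disjoint alternating cycles $C_f$. Put
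$$X^+=X\cup\bigcup C_f,\qquad F'=F\triangle\bigcup C_f.$$
Each $C_f$ meets $X$ only in $f$. So $F'$ contains all rungs and ties, and each $Z_j$ is still alternating.

The three applications of Lemma 3.5 give $R$-convexity, and $X^+$ has $O(mL^3)$ vertices. It is built from three levels of long paths, which gives the bound $O(s^3)$. For (A2), the cycles $C_f$ alternate, and the stems at the vertices $u_0$ leave $X^+$.

It remains to prove (A3). Either perfect matching of $Z_j$ forms, with the rungs, two paths covering $Z_j$ and its rungs. Their pairs of ends are $\{u_0,u_1\},\{u_{-1},u_k\}$ for one matching, and $\{u_0,u_{-1}\},\{u_1,u_k\}$ for the other. If the two paths lie on different cycles of the 2-factor, flipping $Z_j$ merges these cycles. Repeat this while possible. At the end, because of the ties, all vertices of $X$ lie on one cycle. Every cycle meets $X$, so this cycle is Hamiltonian. ∎

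## 4 Alternating cycles meeting every long path

Put $\ell_0=\lfloor L^{0.8}\rfloor$. This section proves the following lemma.

**Lemma 4.1.** *There are disjoint alternating cycles avoiding $X^+$, called **toggles**, with the following properties.*

- ***(T1)** Each toggle has length $O(L)$ and is $L^{0.9}$-convex. Their total length is $o(n)$.*
- ***(T2)** Every path of $\ell_0$ edges in $F'$ meets $X$ or a toggle.*
- ***(T3)** The union of $F'$ and the toggles has connected subgraphs, called **clusters**, each meeting $X$ and having at most $e^{O(\omega^6)}$ vertices. Every toggle lies in a cluster, and every vertex lies in at most five clusters.*

We first choose short alternating paths to ensure (T2), and then close them up. All trajectories in this section are in the guide.

Put $\Lambda=\lfloor L^{0.6}\rfloor$ and $s_0=\lceil\omega^2\rceil$. Let $h$ be least with $K^h\ge L^{1.1}$. A **piece** is a trajectory of at most $\Lambda$ steps. At its last state, "outward" means forward, and at its first state it means backward.

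A **branch** is an outward trajectory of $h$ steps from an end of a piece, and its **tip** is the state it reaches. Arcs have no interior states, so by girth the $K^h$ branches at an end have distinct tips. The **hull** of a piece is its union with all its branches. It is a tree with $O(L^{1.1})$ vertices and no three consecutive edges of $F$.

A **leap** is a random trajectory, forward or backward, of $s_0+\mathrm{Bin}(s_0,1/2)$ steps. It **hits** a set if it visits that set outside its initial dart. Given a vertex set $O$, a state is **safe** in a direction if a leap in that direction hits $O$ with probability at most $0.01$.

**Lemma 4.2.** *There are disjoint pieces avoiding $X^+$, of which $m$ are called special and the rest ordinary, and a set $O$ containing $V(X^+)$ and all their hulls, such that:*

- ***(P1)** The special pieces are joined to $X$ by disjoint $F'$-paths of bounded length. Every $F'$-path of $\ell_0$ edges avoiding $X$ meets an ordinary piece.*
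- ***(P2)** At each end of each piece, at least half the branches are **clear**: they avoid $X^+$, meet no other hull outside their initial dart, and have a tip that is safe in the outward direction.*
- ***(P3)** From any state, a leap in either direction ends at a state safe in that direction with probability at least $0.99$.*

*Proof.* Follow $F'$ out of $X^+$ along each of the $m$ edges in (A2). By (G2), one of the next $T$ edges lies on an arc. Take these arcs as the special pieces. They leave the $F'$-path immediately, so their outward trajectories move away from $X^+$ in distinct attached trees. Let $O_0$ consist of $V(X^+)$ and the special hulls.

*Candidates.* Call an edge of $F$ **remote** if it lies on an arc and is at distance at least $R/10$ from $X^+$. Put $N=\lceil L^3\rceil$. Make each piece of $\Lambda$ steps at distance greater than $20Ts_0$ from $X^+$ a **candidate**, independently with probability $NK^{-\Lambda}$.

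By the entry bound, almost all pieces through an arc containing a remote edge are eligible. By Chernoff's inequality we can fix the candidates so that each state is an end of $O(N)$ of them, each vertex lies on $O(N\Lambda)$, and each remote edge lies on $\Omega(N\Lambda)$. Each vertex then lies in $O(NL^{1.1})$ of their hulls.

*Selection.* Select each candidate independently with probability $L^{-1.3}/N$. Let $O$ be the union of $O_0$ and the selected hulls. Call a selected candidate **good** if it meets no other selected candidate and satisfies (P2) with respect to all selected hulls. The good candidates will be the ordinary pieces.

Suppose $W$ is selected. The expected number of other selected candidates meeting it is $O(\Lambda^2L^{-1.3})=o(1)$. A branch followed by a leap has $O(s_0)$ vertices and avoids $O_0$, and the leap does not hit the hull of $W$. Each of these vertices lies in another selected hull with probability $O(L^{-0.2})$. By Markov's inequality, $W$ is good with probability $1-o(1)$.

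Let the **reach** of $W$ be its union with all outward trajectories of $3s_0$ steps. Whether $W$ is good depends only on candidates whose hulls meet its reach.

*Meeting long paths.* Let $S$ be an $F'$-path of $\ell_0$ edges avoiding $X$. Of any two vertices $R/2$ apart along $S$, one is at distance greater than $R/5$ from $X^+$. Otherwise convexity would force $S$ to use consecutive edges of $X^+$. By (G2), $S$ therefore contains $\Omega(\ell_0/R)$ remote edges, any two separated by at least three edges.

For such an edge $e$, let $E_e$ be the event that it lies on a good candidate. Good candidates are disjoint, so $\mathbb P(E_e)=\Omega(\Lambda L^{-1.3})$. The events $E_e$ are independent. Indeed, the reach of a candidate through $e$ leaves $S$ at the ends of $e$. By girth, a hull meeting such reaches for two different edges would contain the part of $S$ between them, and hence three consecutive edges of $F$. So $S$ misses all good candidates with probability at most $\exp(-L^{0.09})$.

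*Safety.* Fix a state and a direction. Let $Z$ be the expected number of steps numbered $s_0+1,\dots,4s_0$ in which the walk visits $O$. By (A1) and (1), the set $O_0$ contributes at most $L^{O(1)}e^{-\kappa s_0}=o(1)$. The selected hulls contribute independent terms, each at most $L^{-2}$, of total mean $O(s_0L^{-0.2})$. Hence $\mathbb P(Z>10^{-4})\le e^{-\Omega(L^2)}$. If $Z\le10^{-4}$, the second of two leaps hits $O$ with probability at most $10^{-4}$, and Markov's inequality gives (P3).

Each of these bad events depends on $e^{O(\omega^2)}$ selections, and each selection affects $e^{O(\omega^2)}$ events. Lemma 3.2 lets us avoid them all. The reaches of special pieces avoid all candidate hulls, so all their branches are clear. ∎

The tips of clear branches are distinct, so there are $O(n/L^{1.1})$ pieces. To close them up we use Haxell's theorem.

**Theorem 4.3** (Haxell [Ha]). *Let $\mathcal H_i$ be finitely many families of sets of size at most $k$. Suppose that for every nonempty set $I$ of indices and every $U$ with $|U|\le(2k-1)(|I|-1)$, some member of $\bigcup_{i\in I}\mathcal H_i$ avoids $U$. Then one can choose pairwise disjoint sets, one from each $\mathcal H_i$.*

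### Proof of Lemma 4.1

*Forming teams.* From one end of each ordinary piece $W$, follow $F'$ away from $W$ until reaching $X$ or an ordinary piece. Call this path $J(W)$. It has at most $\ell_0+1$ edges, and by girth it does not return to $W$. Each vertex lies on at most three such paths.

Join $W$ to the piece at which $J(W)$ ends, if there is one. The resulting graph on ordinary pieces has maximum degree $O(\Lambda)$. Partition its non-isolated vertices into stars with at least two vertices.

Start $m$ chains, each consisting of one special piece, which we call **open**. Process the stars in turn. Choose two pieces $W,W'$ of the current star. Append the star to a shortest chain whose open piece is at distance greater than $g/2$ from $W$. Pair $W$ with that piece, and make $W'$ the new open piece. At most $n^{1/4+o(1)}$ chains are ineligible at any time, so every chain receives $O(n/m)$ stars.

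A **team** is one of these pairs or an unpaired piece. We will put each team on its own toggle. Then (T2) follows from (P1).

For (T3), form a cluster from each chain. Take its toggles, the paths $J(W)$ of its ordinary pieces, and the path from its special piece to $X$. For an isolated ordinary piece $W$, take its toggle together with $J(W)$, which ends in $X$. These clusters have the required properties.

*Closing the teams.* Call an alternating cycle **admissible** for a team if it is $L^{0.9}$-convex and consists of the team's pieces, a clear branch at each end, and routes between the tips that otherwise avoid $O$. Admissible cycles for different teams can meet only outside $O$.

Apply Theorem 4.3 to the vertex sets of admissible cycles outside $O$. Let $I$ be a nonempty set of teams, and let $U$ be a set of $O(L|I|)$ vertices outside $O$. We must find an admissible cycle avoiding $U$ for some team in $I$.

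Let $n_0=\Theta(n)$ be the number of states. Fix a direction, and let $Q$ be the matrix of a leap. It is doubly stochastic, with norm $\sigma=o(1)$ on $\mathbf 1^\perp$. Let $B_0$ consist of the states from which a leap hits $U$ with probability greater than $0.01$. Then $|B_0|=O(s_0|U|)=o(n)$.

Starting from $B=B_0$, repeatedly add any state from which a leap ends in $B$ with probability greater than $0.01$. If $B_0$ is empty, nothing is added. Otherwise the process stops before $|B|=2|B_0|$, since at that moment we would have
$$0.01|B_0|\le\langle\mathbf 1_B,Q\mathbf 1_B\rangle\le|B|^2/n_0+\sigma|B|=o(|B|).$$
The two directions together thus exclude $O(s_0L|I|)=o(K^h|I|)$ states. By (P2), some team in $I$ has, at each of its ends, a clear branch whose tip is not excluded. Fix these branches.

From a safe state outside $B$, with probability at least $0.96$ a leap does not hit $O\cup U$ and ends at a safe state outside $B$. Start at a chosen tip, and condition each successive leap on this event. The distributions $\mu_j$ of the resulting states satisfy $\mu_{j+1}\le\mu_jQ/0.96$, so
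$$\|\mu_{j+1}\|^2\le1.09\big(1/n_0+\sigma^2\|\mu_j\|^2\big).$$
After $J=\lceil\ell/s_0\rceil$ leaps, $\|\mu_J\|^2\le1.2/n_0$. Two probability vectors with this bound have inner product at least $0.8/n_0$.

Apply this forwards from one tip and backwards from another. The routes between them that otherwise avoid $O\cup U$ have total weight at least
$$0.96^{2J}\cdot0.8/n_0=n^{-1-o(1)}.$$
If the team has $i\in\{1,2\}$ pieces, join them cyclically by $i$ such routes. The resulting closed alternating walks have total weight at least $n^{-i-o(1)}$.

Put $\rho=L^{0.9}$ and $s=\lfloor g/(20T)\rfloor$. Suppose such a walk has two positions within distance $\rho$ in $H$ but more than $\rho$ apart along the walk. By girth they are more than $g-\rho$ apart along the walk. One of them is $s$-deep on a route. Otherwise both would be within $g/10$ edges of the same piece, or the two pieces would be within distance $g/2$.

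Fix the other route, if there is one, and apply Lemma 3.4. The walks with such a pair of positions have total weight at most
$$L^{O(1)}d^\rho e^{-\kappa s}n^{-i}=n^{-i-\Omega(1)}.$$
So some walk has no such pair. It is a $\rho$-convex cycle, as required.

Theorem 4.3 now gives the toggles. Their total length is $O(L)\cdot O(n/L^{1.1})=o(n)$. ∎

## 5 From 2-factors to Hamilton cycles

We now flip toggles so that every cycle meets $X$.

Let $w$ be a toggle vertex. Leave $w$ along its $F'$-edge outside the toggle, and follow $F'$ until first reaching a toggle or $X$. This path is the **wire** at $w$, and it has at most $\ell_0+1$ edges. Let $\tau(w)$ be its other end if that lies on a toggle, and put $\tau(w)=\infty$ otherwise. Where finite, $\tau$ is an involution.

A **track** of $k$ steps is a sequence of toggle vertices $v_0,\dots,v_k$ in which $v_{i+1}=\tau(w_i)$ for a neighbour $w_i$ of $v_i$ on its toggle. It describes a non-backtracking walk of length at most $k(\ell_0+2)$. Let $\mathbf A$ be the matrix with entry $1/2$ for every track of one step. Its row and column sums are at most 1.

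**Lemma 5.1.** *For some $k_1=e^{O(\omega^6)}$, the entries of $\mathbf A^{k_1}$ sum to at most $1/n$.*

*Proof.* Let $f$ be a real function on toggle vertices, and set $f(\infty)=0$. Summing over ordered pairs $(v,w)$ of neighbours on toggles,
$$\langle f,(I-\mathbf A)f\rangle=\frac14\sum_{(v,w)}\big(f(v)-f(\tau(w))\big)^2+\frac12\sum_{\tau(w)=\infty}f(w)^2 .$$
Put $\varphi(w)=|f(w)|+|f(\tau(w))|$. This function takes equal values at the two ends of a wire between toggles. Moreover,
$$\sum_{vw\text{ on a toggle}}(\varphi(v)-\varphi(w))^2+\sum_{\tau(w)=\infty}\varphi(w)^2\le8\langle f,(I-\mathbf A)f\rangle .$$

Let $C=e^{O(\omega^6)}$ bound the cluster sizes. Join each toggle vertex to $X$ by a shortest path in its cluster. This path consists of toggle edges and whole wires. Apply Cauchy–Schwarz along it, and sum over all toggle vertices. By (T3),
$$\|f\|^2\le\|\varphi\|^2\le40C^2\langle f,(I-\mathbf A)f\rangle .$$
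It follows that $\|e^{t(\mathbf A-I)}\|\le e^{-t/(40C^2)}$ for $t\ge0$.

The vectors $\mathbf A^j\mathbf 1$ decrease with $j$, and a Poisson variable of mean $t$ is at most $2t$ with probability at least $1/2$. Therefore $\mathbf A^{2t}\mathbf 1\le2e^{t(\mathbf A-I)}\mathbf 1$ for integers $t$. Take $k_1=2\lceil C^2L^2\rceil$. ∎

*Proof of Theorem 3.1.* Flip each toggle independently with probability $1/2$, obtaining a 2-factor $F''$ from $F'$. Call a track **fresh** if $v_0,\dots,v_{k-1}$ lie on different toggles. A fresh track lies in $F''$ with probability $2^{-k}$. We forbid fresh tracks of $k_1$ steps. We also forbid **loops**, which are fresh tracks of between 1 and $k_1$ steps with $v_0$ and $v_k$ on the same toggle.

The tracks of the first kind have total probability at most $1/n$. For loops, put $k_0=\lfloor L^{0.9}/(2\ell_0+4)\rfloor=\Theta(L^{0.1})$. By (T1), every loop has at least $2k_0$ steps. By girth, two vertices are joined by at most one track of $k_0$ steps. Hence all entries of $\mathbf A^j$ are at most $2^{-k_0}$ for $j\ge k_0$.

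For a given vertex $z$, the loops of $k$ steps with $v_i=z$ have total probability at most
$$\sum_{u,u'\text{ on one toggle}}\mathbf A^i(u,z)\,\mathbf A^{k-i}(z,u')=O(L2^{-k_0}),$$
because $i\ge k_0$ or $k-i\ge k_0$. So the bad events depending on a given toggle have total probability
$$1/n+O(k_1^2L^22^{-k_0})\le1/(4k_1).$$
By Lemma 3.2, some $F''$ contains no forbidden track.

Suppose a cycle of $F''$ avoids $X$. By (T2) and girth it meets a toggle, so it consists of toggle edges alternating with wires. Following it produces a fresh track of $k_1$ steps or, at the first repeated toggle, a loop. Both are impossible. Thus (A3) applies. Only edges of $X^+$ and of toggles have been changed, and there are $o(n)$ of them. ∎

It remains to supply the initial 2-factor. A **fractional 2-factor** is a vector $x\in[0,1]^{E(G)}$ with sum 2 at every vertex.

**Lemma 5.2.** *Let $0<\varepsilon\le1$, and let $x$ be a fractional 2-factor of a $(d,\gamma)$-expander with $d\ge3$ and girth greater than $2/(\gamma\varepsilon)$. Then $x'=(1-\varepsilon)x+2\varepsilon/d$ is a convex combination of 2-factors.*

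*Proof.* By Edmonds' description of the 2-factor polytope [Sc, Chapter 30], we must check that
$$\sum_{e\in\partial S\setminus I}x'_e+\sum_{e\in I}(1-x'_e)\ge1$$
for every vertex set $S$ with $|S|\le n/2$ and every odd subset $I$ of its edge boundary $\partial S$. Every term is at least $\varepsilon/d$, so assume $|\partial S|<d/\varepsilon$. Since $|\partial S|\ge\gamma d|S|/2$, the set $S$ induces a forest.

The degree equations at the vertices of $S$ are therefore totally unimodular. On the edges meeting $S$, the vector $x'$ is a convex combination of 0–1 solutions. Each of these uses an even number of edges of $\partial S$, and so satisfies the inequality. ∎

*Proof of Theorem 1.1.* Lemma 5.2, applied to the constant vector $2/d$, shows that $G$ has a 2-factor. Given any 2-factor, apply Theorem 2.2 with $\varepsilon/2$, and then Theorem 3.1. Increasing $g_0$ makes $n$ as large as needed in terms of $d,T,\varepsilon$. ∎

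## 6 Colour-biased Hamilton cycles

We finish by proving Theorem 1.3.

For the upper bound we use the colouring familiar from the dense case [BCJP, FHLT]. Take an independent set $A$ of size $\min\{\alpha(G),\lfloor\frac{r-1}{2r}n\rfloor\}$, and split it evenly into $A_1,\dots,A_{r-1}$. Give colour $i$ to the edges meeting $A_i$, and colour $r$ to the rest. Every Hamilton cycle has $2|A_i|\le n/r+2$ edges of colour $i<r$, and $n-2|A|\le n/r+2D+2$ edges of colour $r$.

For the lower bound, fix a colouring attaining $M(G,r)$, and put $\delta=M(G,r)/n-1/r+\varepsilon$. By Theorem 1.1, $\delta>0$. We show that $D=O(\delta n)$, where implied constants depend only on $d,r,\gamma$. We may assume that $\delta$ is small.

Let $w_j$ be the indicator of colour $j$. By Lemma 5.2 and Theorem 1.1, every fractional 2-factor has weight at most $(1/r+\delta)n$ in each colour. It therefore has weight $n/r+O(\delta n)$ in each colour. Apply this to $2/d\pm y$, where $y$ has sum zero at every vertex and $\|y\|_\infty\le1/d$. We get $\langle w_j,y\rangle=O(\delta n)$. Linear programming duality gives functions $h_j\colon V(G)\to\mathbb R$ with
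$$\sum_{uv\in G}|w_j(uv)-h_j(u)-h_j(v)|=O(\delta n). \tag{2}$$
Replacing $h_r$ by $\frac12-\sum_{j<r}h_j$, we may assume that $\sum_jh_j=\frac12$.

Put $z_j=e^{2\pi ih_j}$. By (2), $\sum_{uv}|z_j(u)-\overline{z_j(v)}|^2=O(\delta n)$. Apply the gap at the top of the spectrum to the real part of $z_j$, and the gap at the bottom to its imaginary part. It follows that $z_j$ is at squared distance $O(\delta n)$ from a real constant, which we may take to be $1$ or $-1$.

Thus, apart from $O(\delta n)$ vertices, either $h_j$ is everywhere within $1/(10r)$ of $\mathbb Z$, or it is everywhere within $1/(10r)$ of $\mathbb Z+\frac12$. As $\sum_jh_j=\frac12$, the second alternative holds for some $j$.

For this $j$, let $h(v)$ be the integer nearest to $\frac12-h_j(v)$. By (2), all but $O(\delta n)$ edges satisfy $h(u)+h(v)=1-w_j(uv)$. Let $A$ consist of the vertices with $h\ge1$ that lie on no exceptional edge. Then $A$ is independent, and it meets all but $O(\delta n)$ of the edges whose colour is not $j$.

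The constant fractional 2-factor shows that colour $j$ has at most $(1/r+\delta)dn/2$ edges. Hence
$$d|A|\ge\Big(1-\frac1r\Big)\frac{dn}2-O(\delta n),$$
which gives $D=O(\delta n)$. ∎
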